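\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}
\newcommand{\Hm}{\overline{H}_{2,m\rightarrow M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ep}{\varepsilon}

\title{\huge Hilbert complexes, hyperconvex manifolds and $L^2$ vanishing for arbitrary K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a hyperconvex manifold of complex dimension $n$ and let $g$ be any K\"ahler metric on $M$, complete or not. We prove that the image of the minimal reduced $L^2$-cohomology of $(M,g)$ in the maximal one is zero in every degree $k\neq n$. When $g$ is complete, this says that there are no nonzero $L^2$ harmonic $(p,q)$-forms with $p+q\neq n$. Thus the vanishing of harmonic forms found by Donnelly and Fefferman needs no hypothesis on the curvature or on a potential of the metric. In particular it holds for the K\"ahler--Einstein metric of every bounded hyperconvex domain. We also construct, for each $n\geq3$, a bounded pseudoconvex domain on which the conclusion fails both for the K\"ahler--Einstein metric and for the Bergman metric. The proof rests on a monotonicity property of the ground state energy of a Schr\"odinger operator on forms along a line of K\"ahler metrics.
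\end{abstract}

\section*{Introduction}

A Stein manifold of dimension $n$ has no cohomology above degree $n$ and no compactly supported cohomology below degree $n$ \cite{AF}. Hence the image of $H^k_c(M)\rightarrow H^k_{dR}(M)$ is zero unless $k=n$. Donnelly and Fefferman \cite{DF} discovered an analytic counterpart of this fact: for the Bergman metric of a strictly pseudoconvex domain, $L^2$ harmonic $(p,q)$-forms vanish when $p+q\neq n$.

Their theorem has been extended many times. Ohsawa and Takegoshi \cite{OT} treated complete K\"ahler metrics having a potential with bounded gradient. Gromov \cite{G} only required a bounded primitive of the K\"ahler form; see \cite{CCL} for a recent quantitative version. Cao and Xavier \cite{CX}, Jost and Zuo \cite{JZ} and McNeal \cite{M} allowed the primitive, or the gradient of the potential, to grow at a controlled rate. Donnelly \cite{Do1}, \cite{Do2} and McNeal \cite{M} checked such conditions on several classes of weakly pseudoconvex domains.

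All these results assume something about a primitive of the K\"ahler form \emph{itself}, so applying them requires information on the metric near the boundary. Forms of type $(p,0)$ and $(n,q)$, and their conjugates, are an exception. For them an auxiliary plurisubharmonic function, unrelated to the metric, gives a curvature term with a sign; see \cite{De1} and, for a recent application, \cite{DW}. In the remaining bidegrees this term is indefinite, starting with $(1,1)$-forms in dimension three. This leaves the following problem:
\begin{itemize}
\item Does the vanishing outside the middle degree hold on weakly pseudoconvex domains, and for which K\"ahler metrics?
\end{itemize}
To our knowledge, for $n\geq3$ the answer was unknown for the K\"ahler--Einstein metric of a general smoothly bounded pseudoconvex domain, and even for a general complete K\"ahler metric on the ball.

We approach the problem through the groups
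\begin{equation}\label{image}
\Hm^k(M,g):=\im\big(\overline{H}^k_{2,min}(M,g)\longrightarrow\overline{H}^k_{2,max}(M,g)\big)
\end{equation}
studied by Bei \cite{B}. For a complete metric they are the spaces of $L^2$ harmonic forms. Bei showed that for an incomplete metric they retain a non-degenerate Poincar\'e pairing, which the minimal and the maximal groups separately lack. The idea that we take from \cite{B} is that a class in \eqref{image} is detected by pairing two forms which \emph{both} lie in minimal domains. Both can be approximated by compactly supported forms, and on those the metric may be changed near infinity at no cost, even if its quasi-isometry class changes. We need this freedom also when $g$ is complete.

A complex manifold is \textbf{hyperconvex} if it has a smooth strictly plurisubharmonic function $\rho:M\rightarrow[-1,0)$ such that $\{\rho\leq c\}$ is compact for all $c<0$. Our main result is the following.

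\begin{teo}\label{intromain}
Let $M$ be a hyperconvex manifold of dimension $n$ and let $g$ be any K\"ahler metric on $M$. Then
$$\Hm^k(M,g)=0\qquad\text{for all }k\neq n.$$
\end{teo}

\begin{cor}\label{introcor}
A complete K\"ahler metric on a hyperconvex manifold of dimension $n$ has no nonzero $L^2$ harmonic $(p,q)$-forms with $p+q\neq n$. This applies to the K\"ahler--Einstein metric and to the Bergman metric of every bounded hyperconvex domain.
\end{cor}

Hyperconvexity cannot be weakened to pseudoconvexity, even for these two metrics.

\begin{teo}\label{introex}
For each $n\geq3$ there is a bounded pseudoconvex domain $U\subset\mathbb{C}^n$ such that $\Hm^2(U,g)\neq0$ when $g$ is the complete K\"ahler--Einstein metric of $U$, and also when $g$ is its Bergman metric.
\end{teo}

Theorem \ref{intromain} comes from a \textbf{weighted estimate} of Donnelly--Fefferman type. For every $\ep>0$ there is $T$ such that
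\begin{equation}\label{introest}
\int_M|u|\,|\alpha|^2dvol_g\leq\ep\|\alpha\|^2+T\big(\|d\alpha\|^2+\|\delta\alpha\|^2\big),\qquad\alpha\in\Omega^k_c(M),\ k\neq n,
\end{equation}
where $u=e^\rho-1$. The constant $T$ depends on the metric only through an upper bound for it on a compact set. To prove this we deform the K\"ahler form $\omega$ to $\omega_s=\omega+s\,dd^cu$ and follow the bottom $e(s)$ of the spectrum of $T\Delta_s+u$. Because the same function $u$ serves as K\"ahler potential and as Schr\"odinger potential, $e'(s)$ is negative up to a small error. Outside the middle degree, failure of \eqref{introest} would make $e(s)$ decrease like $-\log s$, which is impossible since $e(s)\geq-1$.

\medskip

The material is arranged as follows. The first section is abstract. It contains a criterion for the vanishing of the image and a variation formula for a Hilbert complex whose scalar products depend on a parameter. In the second section we prove \eqref{introest} and Theorem \ref{intromain}, in a more general form that allows the Levi form of $\rho$ to degenerate; see Theorems \ref{estimate} and \ref{main}. The third section contains Corollary \ref{introcor}, Theorem \ref{introex} and an application to the Friedrichs extension of the Laplacian. The last section discusses the limits of the results.

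\section{Hilbert Complexes}

Our reference for this section is \cite{BL}. A Hilbert complex $(H_i,D_i)$ is a finite sequence of complex Hilbert spaces and closed, densely defined operators $D_i:H_i\rightarrow H_{i+1}$ with $\ran(D_i)\subset Ker(D_{i+1})$. We write $\mathcal{D}(\cdot)$ for domains and omit the index of $D$ when it is clear. The reduced cohomology is $\overline{H}^i(H_*,D_*)=Ker(D_i)/\overline{\ran(D_{i-1})}$. The Laplacian $\Delta_i=D_i^*D_i+D_{i-1}D_{i-1}^*$ is self-adjoint, and it commutes with the projections of the orthogonal decomposition
\begin{equation}\label{kodaira}
H_i=Ker(\Delta_i)\oplus\overline{\ran(D_{i-1})}\oplus\overline{\ran(D_i^*)}.
\end{equation}

The first proposition is the abstract form of the pairing argument of \cite[Section 2.3]{B}.

\begin{prop}\label{criterion}
Let $(H_i,D_i)$ and $(H_i,L_i)$ be Hilbert complexes such that each $L_i$ extends $D_i$. The map $\overline{H}^k(H_*,D_*)\rightarrow\overline{H}^k(H_*,L_*)$ is zero if and only if $Ker(D_k)$ is orthogonal to $Ker(L_{k-1}^*)$.
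\end{prop}

\begin{proof}
The map is zero exactly when $Ker(D_k)\subset\overline{\ran(L_{k-1})}$, and the latter space is $Ker(L_{k-1}^*)^\perp$.
\end{proof}

The next proposition shows that such a scalar product only sees the low part of the spectrum.

\begin{prop}\label{resolvent}
Let $(H_i,D_i)$ be a Hilbert complex, let $\tau>0$ and put $R=(1+\tau\Delta_k)^{-1}$. For every $x\in H_k$,
\begin{equation}\label{res1}
\|Rx\|\leq\|x\|,\qquad\tau\big(\|DRx\|^2+\|D^*Rx\|^2\big)\leq\|x\|^2.
\end{equation}
If $x\in\mathcal{D}(D_k)$ and $y\in\mathcal{D}(D_{k-1}^*)$, then
\begin{equation}\label{res2}
|\ip{x}{y}|\leq|\ip{Rx}{y}|+\sqrt{\tau}\,\big(\|Dx\|\,\|y\|+\|x\|\,\|D^*y\|\big).
\end{equation}
\end{prop}

\begin{proof}
The spectral theorem gives \eqref{res1}. By \eqref{kodaira} the operator $D^*DR$ is bounded and self-adjoint. Since $x-Rx=\tau\Delta_kRx$, we get
$$\ip{x}{y}-\ip{Rx}{y}=\tau\ip{Dx}{DRy}+\tau\ip{D^*Rx}{D^*y},$$
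and \eqref{res2} follows from \eqref{res1}.
\end{proof}

Now keep the operators $D_i$ fixed and let the scalar products vary. Suppose that on each $H_i$ we have
$$\ip{x}{y}_s=\ip{B_sx}{y}_0,\qquad s\geq0,$$
where $B_s$ is bounded, positive, invertible and of class $C^2$ in $s$ for the operator norm. Put $A_s=B_s^{-1}B_s'$, so that $\frac{d}{ds}\ip{x}{y}_s=\ip{A_sx}{y}_s$. Let $\Delta_s$ be the Laplacian in degree $k$ for these scalar products. Fix $T>0$ and a bounded operator $V$ on $H_k$ which is self-adjoint for all of them, and set
$$e(s)=\inf\spec(T\Delta_s+V).$$
We need a formula of Hellmann--Feynman type which does not assume that $e(s)$ is an eigenvalue.

\begin{teo}\label{variation}
The function $e$ is locally Lipschitz on $[0,\infty)$. Let $s>0$ be a point where it is differentiable, and let $x_j\in\mathcal{D}(\Delta_s)$ satisfy $\|x_j\|_s=1$ and $(T\Delta_s+V-e(s))x_j\rightarrow0$. Then
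$$e'(s)=T\lim_{j\rightarrow\infty}\Big(\ip{ADx_j}{Dx_j}-\ip{AD^*x_j}{D^*x_j}+\re\ip{Ax_j}{(DD^*-D^*D)x_j}\Big),$$
where $A$, the adjoints and the scalar products are taken at the parameter $s$.
\end{teo}

\begin{proof}
After adding a constant we may assume that $V\geq1$. This is a condition on the spectrum of $V$, so it holds for every $s$. Put $R_s=(T\Delta_s+V)^{-1}$.

The domain of $D^*$ moves with $s$. To avoid this we use the mixed formulation of the Laplacian, as in \cite{AFW}. Give $\mathcal{X}=\mathcal{D}(D_{k-1})\oplus\mathcal{D}(D_k)$ the graph norm. For $\xi=(\sigma,x)$ and $\xi'=(\sigma',x')$ in $\mathcal{X}$, define the bounded hermitian form
$$b_s(\xi,\xi')=T\big(\ip{Dx}{Dx'}_s+\ip{D\sigma}{x'}_s+\ip{x}{D\sigma'}_s-\ip{\sigma}{\sigma'}_s\big)+\ip{Vx}{x'}_s.$$
For $\xi'=(-\sigma,x+cD\sigma)$ we have
$$\re b_s(\xi,\xi')=T\|Dx\|_s^2+T\|\sigma\|_s^2+\ip{Vx}{x}_s+cT\|D\sigma\|_s^2+c\re\ip{Vx}{D\sigma}_s.$$
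For small $c>0$ this is at least a positive multiple of $\|\xi\|_{\mathcal{X}}\|\xi'\|_{\mathcal{X}}$. So the self-adjoint operator on $\mathcal{X}$ that represents $b_s$ is invertible.

If $f\in H_k$ and $x=R_sf$, then $\xi=(D^*x,x)$ is the solution of $b_s(\xi,\xi')=\ip{f}{x'}_s$ for all $\xi'\in\mathcal{X}$. Hence $R_s$ is of class $C^2$ in $s$ for the operator norm, and
\begin{equation}\label{dR}
\frac{d}{ds}\ip{R_sf}{f}_s=2\re\ip{A_sf}{x}_s-b_s'(\xi,\xi).
\end{equation}

For $f\neq0$ let $q_f(s)=\ip{R_sf}{f}_s/\ip{f}{f}_s$. Then $1/e=\sup_fq_f$. On compact intervals $q_f'$ and $q_f''$ are bounded independently of $f$. Therefore $1/e$ is locally Lipschitz, and so is $e$.

Now take $s$ and $x_j$ as in the statement, and put $f_j=(T\Delta_s+V)x_j=e(s)x_j+o(1)$. Then $q_{f_j}(s)\rightarrow1/e(s)$. If $\ell$ is a limit point of $q'_{f_j}(s)$, we have
$$1/e(s+t)\geq1/e(s)+t\ell-Ct^2$$
for small $t$ of both signs. Thus $q'_{f_j}(s)\rightarrow-e'(s)/e(s)^2$. On the other hand, with $\xi_j=(D^*x_j,x_j)$, formula \eqref{dR} gives
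$$q'_{f_j}(s)=e(s)^{-2}\big(e(s)\ip{Ax_j}{x_j}-b_s'(\xi_j,\xi_j)\big)+o(1).$$
It follows that $e'(s)$ is the limit of
\begin{multline*}
T\big(\ip{ADx_j}{Dx_j}-\ip{AD^*x_j}{D^*x_j}+2\re\ip{Ax_j}{DD^*x_j}\big)\\
+\re\ip{Ax_j}{(V-e(s))x_j}.
\end{multline*}
Substituting $(V-e(s))x_j=-T(DD^*+D^*D)x_j+o(1)$ gives the formula.
\end{proof}

\section{Geometric Applications}

All forms are complex valued. For a riemannian manifold $(M,g)$, let $d_{min}$ and $\delta_{min}$ be the closures of $d$ and of its formal adjoint $\delta$ on $\Omega^*_c(M)$, and let $d_{max}=\delta_{min}^*$. The groups in \eqref{image} are formed from the Hilbert complexes $(L^2\Omega^i(M,g),d_{min/max,i})$. By Proposition \ref{criterion},
\begin{equation}\label{perp}
\Hm^k(M,g)=0\iff Ker(d_{min})\perp Ker(\delta_{min})\ \text{ in }L^2\Omega^k(M,g).
\end{equation}
When $g$ is complete, $d_{min}=d_{max}$.

\subsection{Some consequences of the K\"ahler identities}

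In this subsection $(M,\omega)$ is a complete K\"ahler manifold. Put $d^c=i(\overline\partial-\partial)$, let $\delta^c$ be its formal adjoint, and let $\Lambda$ be the adjoint of $\omega\wedge$. We use the K\"ahler identities \cite[Chapter VI]{De3} in the form
$$[\Lambda,d]=-\delta^c,\qquad[\Lambda,d^c]=\delta,\qquad\Delta=d\delta+\delta d=d^c\delta^c+\delta^cd^c,$$
together with the fact that each of $d,\delta$ anticommutes with each of $d^c,\delta^c$.

Let $Q=d+\delta$. All powers of $Q$ are essentially self-adjoint on $\Omega^*_c(M)$ \cite{C}. Hence $\Omega^*_c(M)$ is dense in $W^j:=\mathcal{D}(Q^j)$ for the graph norm. Each $P\in\{d,\delta,d^c,\delta^c\}$ commutes with $\Delta$ and satisfies $P^*P+PP^*=\Delta$. So $P$ maps $W^{j+1}$ to $W^j$, with $\|Q^jP\alpha\|\leq\|Q^{j+1}\alpha\|$. Multiplication by a bounded Lipschitz function $f$ preserves $W^1$, and
\begin{equation}\label{leibniz}
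\|Q(f\alpha)\|\leq\sup|f|\,\|Q\alpha\|+\sup|df|\,\|\alpha\|.
\end{equation}

We introduce two second order operators and a bounded hermitian form on $W^1$:
$$N=d\delta-\delta^cd^c=d^c\delta^c-\delta d,\qquad F=d\delta-\delta d,$$
$$\nu(\alpha,\beta)=\ip{\delta\alpha}{\delta\beta}-\ip{d^c\alpha}{d^c\beta}.$$
The operators $N$ and $F$ are symmetric and commute with $\Delta$, and $\|N\alpha\|\leq2\|\Delta\alpha\|$. The form $\nu(\alpha,\beta)$ equals $\ip{N\alpha}{\beta}$ if $\alpha\in W^2$, and $\ip{\alpha}{N\beta}$ if $\beta\in W^2$.

\begin{lemma}\label{square}
For $\alpha\in W^3$ and $\beta\in W^1$ we have $\|F\alpha\|=\|\Delta\alpha\|$, $\|QF\alpha\|=\|Q^3\alpha\|$ and
$$\nu(\Delta\alpha,\beta)=\ip{QN\alpha}{Q\beta},\qquad\nu(\Delta\alpha,F\alpha)=\|QN\alpha\|^2.$$
\end{lemma}

\begin{proof}
By density we may work with compactly supported smooth forms. The first formula for $\nu$ is then clear. The operators $a=\delta d$ and $b=\delta^cd^c$ commute and satisfy $a^2=\Delta a$ and $b^2=\Delta b$. Moreover $N=\Delta-a-b$ and $F=\Delta-2a$. Therefore $F^2=\Delta^2$, which gives the two equalities of norms, and
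$$N(F-N)=(\Delta-a-b)(b-a)=0.$$
Hence $\nu(\Delta\alpha,F\alpha)=\ip{\Delta NF\alpha}{\alpha}=\ip{\Delta N^2\alpha}{\alpha}=\|QN\alpha\|^2$.
\end{proof}

\begin{lemma}\label{commutator}
Let $v$ be a smooth real function such that $|v|\leq1$ and such that $dv$ and $dd^cv$ are bounded. Let $A=[\Lambda,dd^cv\wedge]$. For $\alpha\in W^2$ and $\beta\in W^1$,
\begin{equation}\label{comm}
|\ip{A\alpha}{\beta}-\nu(v\alpha,\beta)|\leq2\|\Delta\alpha\|\,\|\beta\|+2\|Q\alpha\|\,\|Q\beta\|.
\end{equation}
\end{lemma}

\begin{proof}
Write $\mathsf{v}$ for the operator of multiplication by $v$. Exterior multiplication by $dd^cv$ is the anticommutator of $d$ with $[d^c,\mathsf{v}]$, that is,
$$d\,d^c\,\mathsf{v}-d\,\mathsf{v}\,d^c+d^c\,\mathsf{v}\,d-\mathsf{v}\,d^c\,d.$$
Since $\Lambda$ commutes with $\mathsf{v}$, the K\"ahler identities give
$$A=N\mathsf{v}+\mathsf{v}N+\delta\,\mathsf{v}\,d+\delta^c\,\mathsf{v}\,d^c-d\,\mathsf{v}\,\delta-d^c\,\mathsf{v}\,\delta^c.$$
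So for compactly supported smooth forms, $\ip{A\alpha}{\beta}-\nu(v\alpha,\beta)$ equals
$$\ip{vN\alpha}{\beta}+\ip{v\,d\alpha}{d\beta}-\ip{v\,\delta\alpha}{\delta\beta}+\ip{v\,d^c\alpha}{d^c\beta}-\ip{v\,\delta^c\alpha}{\delta^c\beta}.$$
The Cauchy--Schwarz inequality gives \eqref{comm} for such forms. Both sides are continuous on $W^2\times W^1$, so the lemma follows.
\end{proof}

Note that no derivative of $v$ occurs on the right hand side of \eqref{comm}. This is why the next estimate is uniform in the metric.

\subsection{A weighted estimate for complete metrics}

\begin{teo}\label{estimate}
Let $(M,\omega)$ be a complete K\"ahler manifold of dimension $n$. Let $u:M\rightarrow[-1,0]$ be a smooth function such that, for some constant $C$,
$$du\wedge d^cu\leq dd^cu\leq C\omega.$$
Let $0<\ep\leq1$, $\kappa>0$ and $1\leq r\leq n$. Suppose that at each point of $\{u<-\ep/4\}$ at least $r$ eigenvalues of $dd^cu$ with respect to $\omega$ are $\geq\kappa$. Put
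$$T=2^{15}\,n\,\kappa^{-1}\ep^{-2}\exp(2^{10}\ep^{-2}).$$
If $k<r$ or $k>2n-r$, then every $k$-form $\alpha\in W^1$ satisfies
\begin{equation}\label{hardy}
\int_M|u|\,|\alpha|^2dvol\leq\ep\|\alpha\|^2+T\|Q\alpha\|^2.
\end{equation}
\end{teo}

The essential point is that $T$ does not depend on $C$. The Hodge star operator preserves both sides of \eqref{hardy}, so from now on we assume $k<r$. We first set up the deformation and prove a differential inequality.

For $s\geq0$ let $\omega_s=\omega+s\,dd^cu$. These metrics are K\"ahler, complete and quasi-isometric to $\omega$. So they define one Hilbert complex with varying scalar products. At a point, choose an $\omega$-unitary coframe $\theta_1,\dots,\theta_n$ which diagonalizes $dd^cu$, with eigenvalues $\mu_i\in[0,C]$. The operator $B_s$ of Section 1 multiplies $\theta_I\wedge\overline\theta_J$ by
$$\prod_{i=1}^n(1+s\mu_i)\prod_{i\in I}(1+s\mu_i)^{-1}\prod_{i\in J}(1+s\mu_i)^{-1}.$$
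Hence $B_s$ is smooth in $s$ for the operator norm, and $A_s$ multiplies $\theta_I\wedge\overline\theta_J$ by
\begin{equation}\label{eigen}
\sum_{i=1}^n\lambda_i-\sum_{i\in I}\lambda_i-\sum_{i\in J}\lambda_i,\qquad\lambda_i=\frac{\mu_i}{1+s\mu_i}.
\end{equation}
The $\lambda_i$ are the eigenvalues of $dd^cu$ with respect to $\omega_s$. By the commutator formula in \cite[Chapter VI, Section 5]{De3}, this means that $A_s=[\Lambda_s,dd^cu\wedge]$. Since $du\wedge d^cu\leq dd^cu\leq\omega_s/s$, we also have
\begin{equation}\label{grad}
|du|_{\omega_s}\leq s^{-1/2}.
\end{equation}

Define
$$e(s)=\inf\spec(T\Delta_s+u)\quad\text{on $k$-forms}.$$
Then $e(s)\geq-1$, and \eqref{hardy} is the assertion that $e(0)\geq-\ep$.

\begin{prop}\label{diffineq}
Let $0<s\leq T$ be a point where $e$ is differentiable and $e(s)\leq0$. Then there is a number $y\geq0$ such that:
\begin{enumerate}
\item $e'(s)\leq-y^2+32\,(sT)^{-1/2}$;
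\item if $s\geq2n/\kappa$, then $-e(s)-\ep/4\leq4y\sqrt{s}+12\sqrt{s/T}$.
\end{enumerate}
\end{prop}

\begin{proof}
All operators, norms and spaces in this proof refer to $\omega_s$. Put $v=u-e(s)$. Then $|v|\leq1$ and $dd^cv=dd^cu$, so Lemma \ref{commutator} applies with $A=A_s$.

The operator $T\Delta+v$ is nonnegative and has $0$ in its spectrum. Choose a unit vector $\alpha_j$ in its spectral subspace for $[0,1/j]$, and let $\eta_j=(T\Delta+v)\alpha_j$. Both $\eta_j$ and $(T\Delta+v)\eta_j$ tend to $0$ in $L^2$, so $\eta_j\rightarrow0$ in $W^2$. Thus
\begin{equation}\label{ground}
v\alpha_j=-T\Delta\alpha_j+\eta_j,\qquad\eta_j\rightarrow0\ \text{ in }W^1.
\end{equation}
The sequence $\alpha_j$ is bounded in $W^2$. By \eqref{ground} and \eqref{leibniz} it is then bounded in $W^3$. Passing to a subsequence, we may assume that the following limits exist:
$$a_i=\lim\|Q^i\alpha_j\|\quad(i=1,2,3),\qquad y=\lim T\|QN\alpha_j\|.$$
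By the Cauchy--Schwarz inequality, $a_1^2\leq a_2$ and $a_2^2\leq a_1a_3$. From \eqref{ground}, \eqref{leibniz}, \eqref{grad} and $s\leq T$ we obtain
\begin{equation}\label{bounds}
a_2\leq T^{-1},\qquad a_1\leq T^{-1/2},\qquad Ta_3\leq a_1+s^{-1/2}\leq2s^{-1/2}.
\end{equation}

We prove the first assertion by estimating the three terms in Theorem \ref{variation}. Let $\beta_j$ be either $d\alpha_j$ or $\delta\alpha_j$, so that $\beta_j\in W^2$. We have $|\nu(v\beta_j,\beta_j)|\leq2\|\beta_j\|\,\|\Delta\beta_j\|$. Hence Lemma \ref{commutator} gives
$$\limsup|\ip{A\beta_j}{\beta_j}|\leq4a_1a_3+2a_2^2\leq6a_1a_3.$$
For the third term, \eqref{ground} and Lemma \ref{square} give
$$\nu(v\alpha_j,F\alpha_j)=-T\|QN\alpha_j\|^2+o(1)\longrightarrow-y^2/T.$$
Applying Lemma \ref{commutator} with $\beta=F\alpha_j$, we find
$$\limsup\re\ip{A\alpha_j}{F\alpha_j}\leq-y^2/T+2a_2^2+2a_1a_3\leq-y^2/T+4a_1a_3.$$
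Theorem \ref{variation} now yields $e'(s)\leq-y^2+16\,Ta_1a_3$. By \eqref{bounds}, $Ta_1a_3\leq2(sT)^{-1/2}$. This proves the first assertion.

For the second, let $\chi=\max(-u-\ep/4,0)$. Then $0\leq\chi\leq1$, and $|d\chi|\leq s^{-1/2}$ almost everywhere. So $\limsup\|Q(\chi\alpha_j)\|\leq2s^{-1/2}$. By \eqref{ground} and Lemma \ref{square},
$$\nu(v\alpha_j,\chi\alpha_j)=-T\ip{QN\alpha_j}{Q(\chi\alpha_j)}+o(1).$$
Lemma \ref{commutator} and \eqref{bounds} then give
\begin{equation}\label{upper}
\limsup|\ip{A\alpha_j}{\chi\alpha_j}|\leq2ys^{-1/2}+2a_2+4a_1s^{-1/2}\leq2ys^{-1/2}+6(sT)^{-1/2}.
\end{equation}

It remains to bound the left hand side from below. We always have $0\leq s\lambda_i\leq1$. At a point where $\chi>0$, at least $r$ of the $\mu_i$ are $\geq\kappa$. Since $s\geq2n/\kappa$, the corresponding $s\lambda_i$ are $\geq1-\frac{1}{2n}$. By \eqref{eigen}, on $k$-forms at such a point,
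$$sA\geq r-\tfrac12-k\geq\tfrac12.$$
Moreover $\ip{v\alpha_j}{\alpha_j}\leq o(1)$ by \eqref{ground}, that is, $\ip{u\alpha_j}{\alpha_j}\leq e(s)+o(1)$. Therefore
$$2s\ip{A\alpha_j}{\chi\alpha_j}\geq\ip{\chi\alpha_j}{\alpha_j}\geq-\ip{u\alpha_j}{\alpha_j}-\ep/4\geq-e(s)-\ep/4+o(1).$$
Together with \eqref{upper}, this proves the second assertion.
\end{proof}

We can now integrate.

\begin{proof}[Proof of Theorem \ref{estimate}]
Put $s_0=2n/\kappa$ and $S=s_0\exp(2^{10}\ep^{-2})$. Then $\sqrt{S/T}=\ep/128$, and in particular $S\leq T$.

Suppose that $e(0)<-\ep$. The function $e$ is locally Lipschitz. If $s\leq S$ and $e\leq0$ on $[0,s]$, the first assertion of Proposition \ref{diffineq} gives
$$e(s)\leq e(0)+64\sqrt{s/T}<-\ep/2.$$
By continuity, $e<-\ep/2$ on all of $[0,S]$.

For almost every $s\in[s_0,S]$ the second assertion now gives
$$4y\sqrt{s}\geq\ep/4-12\ep/128\geq\ep/8,$$
so $y^2\geq2^{-10}\ep^2/s$. Integrating the first assertion again, we obtain
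$$e(S)\leq e(0)+64\sqrt{S/T}-2^{-10}\ep^2\log(S/s_0)<-\ep/2-1.$$
This contradicts $e(S)\geq-1$. Hence $e(0)\geq-\ep$.
\end{proof}

\begin{rem}
For the Laplacian on functions, the first variation of eigenvalues inside a K\"ahler class was studied by Apostolov, Jakobson and Kokarev \cite{AJK}. The operator \eqref{eigen} is, up to sign, the curvature term of the Bochner--Kodaira--Nakano identity. The deformation lets us use it only where it is definite.
\end{rem}

\subsection{Vanishing of the image for arbitrary K\"ahler metrics}

\begin{defi}
A \textbf{bounded exhaustion of rank $r$} on a complex manifold $M$ is a smooth plurisubharmonic function $\rho:M\rightarrow[-1,0)$ such that $\{\rho\leq c\}$ is compact for all $c<0$ and $dd^c\rho$ has rank at least $r$ at every point.
\end{defi}

A manifold of dimension $n$ is hyperconvex exactly when it has a bounded exhaustion of rank $n$. Thus Theorem \ref{intromain} and estimate \eqref{introest} are the case $r=n$ of the following result.

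\begin{teo}\label{main}
Let $M$ be a complex manifold of dimension $n$ with a bounded exhaustion $\rho$ of rank $r\geq1$, and put $u=e^\rho-1$. Let $g$ be any K\"ahler metric on $M$. Suppose that $k<r$ or $k>2n-r$. Then:
\begin{enumerate}
\item for every $\ep>0$ there is $T$ such that \eqref{hardy} holds for all $\alpha\in\Omega^k_c(M)$;
\item $\Hm^k(M,g)=0$.
\end{enumerate}
\end{teo}

\begin{proof}
The function $u$ is again a bounded exhaustion of rank $r$. Since $e^\rho\leq1$,
$$dd^cu=e^\rho(dd^c\rho+d\rho\wedge d^c\rho)\geq du\wedge d^cu.$$
Let $\omega$ be the K\"ahler form of $g$. Following the method of \cite{De1} and \cite{O}, we approximate it by
$$\omega^t=\omega+t\,dd^c\big(-\log(-u)\big)=\omega+t\Big(\frac{dd^cu}{|u|}+\frac{du\wedge d^cu}{u^2}\Big),\qquad0<t\leq1.$$
The function $-\log(-u)$ is proper and has bounded gradient for $\omega^t$, so $\omega^t$ is complete. Also $dd^cu\leq t^{-1}\omega^t$, and $\omega^t\rightarrow\omega$ smoothly on compact sets as $t\rightarrow0$.

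Fix $0<\ep\leq1$. On the compact set $\{u\leq-\ep/4\}$, the $r$-th largest eigenvalue of $dd^cu$ with respect to $\omega^1$ is bounded below by some $\kappa>0$. Since $\omega^t\leq\omega^1$, the same bound holds with respect to each $\omega^t$. So Theorem \ref{estimate} applies to all the $\omega^t$, with one constant $T$. Letting $t\rightarrow0$ for a fixed $\alpha\in\Omega^k_c(M)$ proves the first assertion.

For the second, take $\alpha,\gamma\in\Omega^k_c(M)$ and work at first with the metric $\omega^t$. Put
$$\tau=T/\ep,\qquad R=(1+\tau\Delta)^{-1},\qquad K_\ep=\{u\leq-\sqrt{\ep}\}.$$
Apply \eqref{hardy} to $R\alpha$ and use \eqref{res1}. This gives
$$\sqrt{\ep}\,\|R\alpha\|^2_{L^2(K_\ep)}\leq\ep\|R\alpha\|^2+T\|QR\alpha\|^2\leq2\ep\|\alpha\|^2.$$
Split $\ip{R\alpha}{\gamma}$ into the integrals over $K_\ep$ and over its complement. Then \eqref{res2} gives
\begin{equation}\label{bilinear}
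|\ip{\alpha}{\gamma}|\leq\|\alpha\|\big(2\ep^{1/4}\|\gamma\|+\|\gamma\|_{L^2(M\setminus K_\ep)}\big)+\sqrt{\tau}\,\big(\|d\alpha\|\,\|\gamma\|+\|\alpha\|\,\|\delta\gamma\|\big).
\end{equation}
Only compactly supported forms occur in \eqref{bilinear}, and $\tau$ does not depend on $t$. Letting $t\rightarrow0$, we conclude that \eqref{bilinear} holds for the metric $g$. By density it extends to all $\alpha\in\mathcal{D}(d_{min})$ and $\gamma\in\mathcal{D}(\delta_{min})$.

Now let $\alpha\in Ker(d_{min})$ and $\gamma\in Ker(\delta_{min})$. The last term of \eqref{bilinear} vanishes. Since $u<0$ everywhere, the sets $K_\ep$ exhaust $M$ as $\ep\rightarrow0$. Hence $\ip{\alpha}{\gamma}=0$, and \eqref{perp} completes the proof.
\end{proof}

\section{Applications to Pseudoconvex Domains}

\subsection{The K\"ahler--Einstein metric and the Bergman metric}

A bounded domain in $\mathbb{C}^n$ is hyperconvex as soon as it has a continuous negative plurisubharmonic exhaustion \cite{KR}. This holds for all bounded pseudoconvex domains with Lipschitz boundary \cite{De2}, and more generally with H\"older boundary \cite{Ch2}. It also holds for finite dimensional Teichm\"uller spaces \cite{Kr}.

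Every bounded pseudoconvex domain has a unique complete K\"ahler--Einstein metric with $Ric=-g$ \cite{CY}, \cite{MY}. The Bergman metric is complete on bounded hyperconvex domains \cite{BP}, \cite{H}, and on hyperconvex manifolds \cite{Ch1}.

\begin{proof}[Proof of Corollary \ref{introcor}]
For a complete metric, $\Hm^k(M,g)$ is the reduced $L^2$-cohomology. By \eqref{kodaira} it is isomorphic to the space of $L^2$ harmonic $k$-forms. So the first statement follows from Theorem \ref{intromain}, and the second from the facts just recalled.
\end{proof}

\subsection{A pseudoconvex domain on which the vanishing fails}

We now prove Theorem \ref{introex}. The example rests on a familiar phenomenon: a metric with Poincar\'e growth along a divisor sees the cohomology of the manifold in which the divisor is put back; compare \cite{Z}.

Let $n\geq3$ and $Y=(\mathbb{P}^1)^{n-1}$. Let $X$ be the open unit disc bundle of $\mathcal{O}_Y(-3,\dots,-3)$ for its standard metric. Over the affine part of $Y$ it is given by
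$$|w|^2\prod_{j=1}^{n-1}(1+|\zeta_j|^2)^3<1.$$
Let $Z\subset X$ be the union of the zero section and of the hypersurfaces $\zeta_j=0,1,\infty$. It is a divisor with normal crossings. Put $U=X\setminus Z$.

The manifold $U$ has the form $\{0<|w|<e^{-\phi(\zeta)}\}$ over the Stein manifold $(\mathbb{C}\setminus\{0,1\})^{n-1}$, with $\phi$ plurisubharmonic. So $U$ is Stein. The map $(\zeta,w)\mapsto(w,w\zeta_1,\dots,w\zeta_{n-1})$ identifies it with a bounded pseudoconvex domain in $\mathbb{C}^n$.

The monomials $f_a=w\zeta^a$, with $0\leq a_j\leq3$, are holomorphic on $X$ and have modulus less than $1$. At every point one of them has nonzero derivative along the fibre. Hence
$$\omega_0=\sum_j\zeta_j^*\omega_{FS}+\sum_add^c|f_a|^2$$
is a K\"ahler form on $X$.

Let $\eta$ be a closed real $2$-form with compact support in $X$ which represents the Thom class. Then
\begin{equation}\label{thom}
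\int_U\eta\wedge\eta^{n-1}=\int_Yc_1\big(\mathcal{O}_Y(-3,\dots,-3)\big)^{n-1}=(-3)^{n-1}(n-1)!\neq0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{introex}]
It is enough to show that $\eta$ and $\eta^{n-1}$ belong to $Ker(d_{min})$ on $(U,g)$. Indeed $*\eta^{n-1}$ then lies in $Ker(\delta_{min})$, and by \eqref{thom} it is not orthogonal to $\eta$. So $\Hm^2(U,g)\neq0$ by \eqref{perp}.

Let $g$ be the K\"ahler--Einstein metric, with K\"ahler form $\omega$. Yau's Schwarz lemma \cite{Y} says that a holomorphic map from a complete K\"ahler manifold with Ricci curvature bounded below to a hyperbolic Riemann surface is Lipschitz. Apply it to $\zeta_j:U\rightarrow\mathbb{C}\setminus\{0,1\}$ and to the maps $f_a$ into the unit disc. We get $\omega\geq c\,\omega_0$ on $U$ for some $c>0$. Therefore $\eta$ and $\eta^{n-1}$ are bounded with respect to $g$.

Each point of $X$ has a neighbourhood whose intersection with $U$ is a product of discs and punctured discs. Since $Ric=-g$, the Ahlfors lemma for volume forms \cite[Section 2.4]{K} bounds $\omega^n$ there by a multiple of the Poincar\'e volume form. The latter is integrable near the centre. So the support of $\eta$ has finite volume, and $\eta$ and $\eta^{n-1}$ are closed $L^2$ forms. As $g$ is complete, they lie in $Ker(d_{min})$.

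Now let $g$ be the Bergman metric. Holomorphic $L^2$ $n$-forms on $U$ extend across $Z$, so $U$ and $X$ have the same space of such forms. The canonical bundle of the total space of $\mathcal{O}_Y(-3,\dots,-3)$ is the pullback of $\mathcal{O}_Y(1,\dots,1)$. The pullbacks of the sections of $\mathcal{O}_Y(1,\dots,1)$, and their products with the $f_a$, are $L^2$ on the relatively compact set $X$. They have no common zero and they define an immersion of $X$ into a projective space. Hence $g$ is the restriction of a smooth K\"ahler metric on $X$.

The set $Z$ is a locally finite union of submanifolds of real codimension two. So there are logarithmic cutoff functions $0\leq\chi_i\leq1$ which vanish near $Z$, tend to $1$ on $U$, and satisfy $\int_{supp(\eta)}|d\chi_i|^2\rightarrow0$. Then $\chi_i\eta\rightarrow\eta$ and $\chi_i\eta^{n-1}\rightarrow\eta^{n-1}$ in the graph norm of $d$. Thus both forms lie in $Ker(d_{min})$.
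\end{proof}

\begin{rem}
Since $U$ is Stein, $H^2_c(U)=0$. So the classes just constructed do not come from the injection of $\im(H^2_c(U)\rightarrow H^2_{dR}(U))$ into $\Hm^2(U,g)$ given in \cite[Section 2.2]{B}.
\end{rem}

\subsection{An application to the Friedrichs extension of $\Delta_k$}

Let $\Delta_k^{\mathcal{F}}$ be the Friedrichs extension of the Laplacian on $\Omega^k_c(M)$.

\begin{cor}\label{friedrichs}
Under the assumptions of Theorem \ref{main}, $Ker(\Delta_k^{\mathcal{F}})=0$. Moreover, for every compact $K\subset M$,
$$\lim_{t\rightarrow\infty}\big\|\mathbf{1}_K\exp(-t\Delta_k^{\mathcal{F}})\big\|_{L^2\rightarrow L^2}=0.$$
\end{cor}

\begin{proof}
Inequality \eqref{hardy} extends by density to the form domain of $\Delta_k^{\mathcal{F}}$. Applying it to $\exp(-t\Delta_k^{\mathcal{F}})\alpha$ and using the spectral theorem, we get
$$\min_K|u|\cdot\big\|\mathbf{1}_K\exp(-t\Delta_k^{\mathcal{F}})\alpha\big\|^2\leq(\ep+T/t)\|\alpha\|^2.$$
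Let $t\rightarrow\infty$ and then $\ep\rightarrow0$. This proves the limit, which implies that the kernel is zero.
\end{proof}

\section{Final considerations}

Theorem \ref{introex} concerns the hypothesis of Theorem \ref{intromain}. The conclusion of Theorem \ref{main} is also sharp, in three respects.

First, the image cannot be replaced by the minimal or by the maximal cohomology. On the Euclidean ball, $\overline{H}^0_{2,max}$ and $\overline{H}^{2n}_{2,min}$ are both one dimensional.

Second, the range of degrees cannot be enlarged. Let $\mathbb{B}^r$ be the unit ball with its Bergman metric. The product $\mathbb{B}^r\times\mathbb{P}^{n-r}$ has a bounded exhaustion of rank $r$. The pullback of $dz_1\wedge\dots\wedge dz_r$ and its Hodge dual are $L^2$ harmonic forms of degrees $r$ and $2n-r$.

Third, there need not be a spectral gap, in contrast with \cite{DF} and \cite{G}. The unit disc has complete conformal metrics which contain flat discs of arbitrarily large radius. For these metrics $0$ lies in the spectrum of the Laplacian on functions.

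We close with two questions that are not settled here.
\begin{itemize}
\item The Bergman metric in Theorem \ref{introex} is incomplete. Do $L^2$ harmonic forms vanish outside the middle degree on every bounded domain whose Bergman metric is complete?
\item Suppose that $M$ has a bounded plurisubharmonic exhaustion which is strictly plurisubharmonic only outside a compact set. Is $\Hm^k(M,g)$ isomorphic to $\im(H^k_c(M)\rightarrow H^k_{dR}(M))$ for every K\"ahler metric $g$ and every $k\neq n$?
\end{itemize}

\end{document}
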